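# Homogenization and invariance principles for the randomized Fisher–KPP equation without the KPP condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\partial_t w=\Delta w+f(x,w)$ on $\mathbb Z^d$ or $\mathbb R^d$, where $f$ is a random non-degenerate monostable reaction with finite range of dependence. We do not impose the KPP condition, so the front need not be governed by the linearized equation, the parabolic Anderson model (PAM). In every dimension we prove that planar fronts have deterministic speeds, and that the equation homogenizes almost surely to a first order geometric motion. If the front is faster than that of the PAM, it stays within distance $t^{1/2+\varepsilon}$ of its deterministic position. On $\mathbb Z$ we prove an invariance principle for all such fronts. We also extend the invariance principle of Černý and Drewitz to all reactions whose front has the speed of the PAM.

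## 1. Introduction

Let $f$ be positive on $(0,1)$ and vanish at both endpoints. Fronts of $\partial_tw=\Delta w+f(w)$ then come in two kinds. Under the KPP condition $f(w)\le f'(0)w$, the front has the speed of the linearized equation and is called *pulled*. Without this condition it can be faster, and is then called *pushed* [AW, HR]. For $f(w)=w(1-w)(1+bw)$, which models cooperation at low density, this happens exactly when $b>2$.

In random media much is known under the KPP condition. Gärtner and Freidlin [GF] found the speed in dimension one. Černý and Drewitz [CD] showed that the maximum of the associated branching random walk stays within $O(\ln t)$ of the front of the PAM, and deduced invariance principles. Their results were carried over to continuous space in [DS], and tightness of the maximum was proved in [CDO, Kr, CDa]. For shape theorems and homogenization in higher dimensions, see [CP, LS, Zl3]. All these works use that the solution is dominated by a linear equation, or that sums of solutions are essentially supersolutions.

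Both properties are lost without the KPP condition. In periodic media, speeds and spreading shapes still exist [We, Ro]. In one-dimensional random media, fronts for ignition reactions were constructed in [NR], and Nolen [No] proved an invariance principle for ignition and bistable fronts. Zlatoš [Zl1] included monostable reactions with sufficiently small slope at zero, and Nadin [Na] constructed critical waves for general reactions. In higher dimensions, Lin and Zlatoš [LZ] obtained the shape of localized solutions by subadditivity, and reduced homogenization to the existence of planar speeds in a suitably strong sense. Zhang and Zlatoš [ZZ] then proved homogenization for ignition reactions with finite range of dependence in dimensions $d\le3$.

As far as we know, general monostable reactions have remained open, including the existence of planar speeds for $d\ge2$. They combine two difficulties. As for ignition, different parts of the front cooperate, so planar speeds cannot be read off from point-to-point passage times. As for KPP, zero is unstable, so the exponentially small leading edge carries information from far ahead and from long ago. Even the width of the front can be unbounded [CDS]. We treat this class in every dimension, whether the front is pushed, pulled, or pushed in some directions only.

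## 2. Definition of the model and main results

Let $\mathbb X$ be either $\mathbb Z^d$, with $\Delta$ the generator of rate one simple random walk, or $\mathbb R^d$, with $\Delta$ the Laplacian. We consider $[0,1]$-valued solutions of
$$\partial_t w=\Delta w+f(x,w),\qquad t>0,\ x\in\mathbb X. \tag{2.1}$$
The reaction $f$ is random, continuous in $x$ and $C^2$ in $w$. We assume that, for deterministic constants $0<2\kappa\le L$,
$$f(x,0)=f(x,1)=0,\qquad f(x,w)\ge\kappa w(1-w),\qquad |\partial_wf|,\,|\partial_w^2f|\le L, \tag{REA}$$
and that, for some $r_0<\infty$,
$$\begin{gathered}\text{the law of } f \text{ is invariant under shifts by }\mathbb Z^d,\text{ and}\\ \text{restrictions of } f \text{ to sets at distance at least } r_0\text{ are independent.}\end{gathered}\tag{ENV}$$
An example is $f(x,w)=\xi(x)w(1-w)(1+b(x)w)$ on $\mathbb Z^d$, with bounded i.i.d. pairs $(\xi(x),b(x))$, $\xi\ge\kappa$ and $b\ge0$. The equation of [CD] is the case $d=1$, $b=0$.

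We write $Q_y=\mathbb X\cap(y+[-\frac12,\frac12]^d)$ for $y\in\mathbb Z^d$. On the lattice, real arguments are rounded.

### 2.1. Behavior of the front in every dimension

For a unit vector $e$, let $w_e$ be the solution with initial condition $\mathbf 1_{\{x\cdot e\le0\}}$.

**Theorem 2.1.** *Assume (REA) and (ENV). There is a deterministic Lipschitz function $v:S^{d-1}\to(0,\infty)$ such that the following holds almost surely.*

*(a) For every $\varepsilon>0$ and all large $t$, uniformly in $e\in S^{d-1}$ and $|x|\le t^2$,*
$$w_e(t,x)\ge1-\tfrac1t\ \text{ if }x\cdot e\le v(e)t-\varepsilon t,\qquad w_e(t,x)\le\tfrac1t\ \text{ if }x\cdot e\ge v(e)t+\varepsilon t. \tag{2.2}$$

*(b) Let $G\subset\mathbb R^d$ be open and non-empty, let $\theta\in(0,1]$, and let $w_n$ solve (2.1) with $\theta\mathbf 1_{nG}\le w_n(0,\cdot)\le\mathbf 1_{nG}$. Put $\mathsf H(p)=|p|\,v(p/|p|)$, and let $\mathcal T$ be the unique non-negative Lipschitz viscosity solution of*
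$$\mathsf H(\nabla\mathcal T)=1\ \text{ in }\mathbb R^d\setminus\overline G,\qquad \mathcal T=0\ \text{ on }\overline G. \tag{2.3}$$
*Then $w_n(nt,nx)\to\mathbf 1_{\{\mathcal T(x)<t\}}$ locally uniformly on $\{(t,x):t>0,\ t\ne\mathcal T(x)\}$.*

In particular, the Freidlin–Gärtner formula holds without the KPP condition. For periodic media this is due to Rossi [Ro].

**Corollary 2.2.** *Assume (REA) and (ENV). If $w(0,\cdot)\ge\theta\mathbf 1_{Q_0}$ has compact support, then almost surely $w(nt,nx)\to\mathbf 1_{\{\mu(x)<t\}}$ in the same sense, where*
$$\mu(x)=\max_{e\in S^{d-1}}\frac{x\cdot e}{v(e)}. \tag{2.4}$$

### 2.2. Comparison with the PAM, and fluctuations

Put $\xi(x)=\partial_wf(x,0)\in[\kappa,L]$. Let $u^y$ solve the PAM
$$\partial_tu=\Delta u+\xi u,\qquad u^y(0,\cdot)=\mathbf 1_{Q_y}.$$
The front of the PAM is described by
$$\overline T(y,x)=\inf\{t\ge1:u^y(t,\cdot)\ge1\text{ on }Q_x\}.$$
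We show in Section 5 that $\overline T(0,nx)/n$ has a deterministic limit $\overline\mu(x)$, and that $\mu\le\overline\mu$. We call the equation *pushed* if
$$\mu(x)<\overline\mu(x)\quad\text{for all }x\ne0. \tag{PUSH}$$
In the example above this holds when $\inf b$ is large, since $\overline\mu$ does not depend on $b$ while the speed tends to infinity with $\inf b$.

**Theorem 2.3.** *Assume (REA), (ENV) and (PUSH). Then Theorem 2.1(a) holds with $t^{1/2+\varepsilon}$ in place of $\varepsilon t$.*

Now let $\mathbb X=\mathbb Z$, and let the functions $f(x,\cdot)$ be i.i.d. Put $v=v(1)$ and $v_0=1/\overline\mu(1)$, so that $v\ge v_0$. For non-constant $\xi$, the Lyapunov exponent $a\mapsto\lim t^{-1}\ln u^0(t,at)$ vanishes at $v_0$. It is linear on an interval $[0,v_c]$ and strictly concave beyond it [CD, Proposition A.3]. The standing assumption of [CD] is $v_0>v_c$.

For a solution with $\theta\mathbf 1_{\{0\}}\le w(0,\cdot)\le\mathbf 1_{-\mathbb N_0}$, define
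$$m(t)=\sup\{x\ge0:w(t,x)\ge1/2\},\qquad\sup\emptyset=0.$$

**Theorem 2.4.** *In this setting, assume (REA) and one of the following:*

*(a) $v>v_0$;*

*(b) $\xi$ is not constant and $v=v_0>v_c$.*

*Then there is $\sigma\in[0,\infty)$ such that the processes*
$$t\mapsto n^{-1/2}\big(m(nt)-vnt\big)$$
*converge in distribution, for the topology of locally uniform convergence, to a Brownian motion of variance $\sigma^2$. In case (b), $\sigma$ depends only on the law of $\xi$ and equals the positive constant $\overline\sigma_{v_0}$ of [CD, Theorem 2.1].*

**Remark 2.5.** Case (a) needs no condition on $v_c$, and $v$ may be arbitrarily close to $v_0$. It includes constant media, for which $\sigma=0$. We do not prove a criterion for $\sigma>0$ in this case.

## 3. Strategy of the proof

Let $T(A,x)$ be the time needed to invade $x$ from a set $A$, and let $\Theta_s(A)$ be the set invaded by time $s$. Discarding the solution outside $\Theta_s(A)$ can only slow it down, so
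$$T(A,x)\le s+T(\Theta_s(A),x)+C.$$
The main step is an approximate converse, proved in Section 6. We restart from the invaded set, give the restarted solution a head start, and run its clock slightly fast. To this we add the *linear* evolution of the discarded leading edge.

The sum is a supersolution if the linear part is large only where the restarted solution is already close to one. This requires that the PAM does not outrun the nonlinear equation, which is the inequality $\mu\le\overline\mu$. Section 5 proves this inequality, with exponential error bounds.

Once restarts are known to cost little, the equation can be compared with a growth model of finite range. Section 7 treats that model by a martingale that explores the invaded set, and proves Theorems 2.1 and 2.3. Section 8 proves Theorem 2.4.

Several ideas are borrowed. Absorbing errors by a time shift goes back to Fife and McLeod [FM]. Zlatoš [Zl1, Zl2] used lower bounds on $\partial_tw$, and slower linear supersolutions when the slope at zero is small. The norms $\alpha_\lambda$ of Section 5 and their duality are those of Sznitman [Sz] and Zerner [Ze], and the block argument follows Kesten [Ke1]. The exploration martingale and the near additivity of planar passage times come from [Ke2, AC], and were used for ignition in [ZZ].

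**Notational conventions.** Assumptions (REA) and (ENV) are in force from now on. Constants $c,C$ may depend on the model and on fixed parameters such as $\varepsilon$ and $\lambda$. They do not depend on sets, directions or scales. An event indexed by $N$ holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-q})$ for every $q$.

A *norm* is a convex, positively homogeneous function comparable to $|\cdot|$; it need not be even. For $A\subset\mathbb Z^d$, put $Q_A=\bigcup_{a\in A}Q_a$, and let $A^{[h]}$ be the set of lattice points within distance $h$ of $A$.

We set $f(x,w)=0$ for $w>1$. By (REA),
$$|f(x,w)-\xi(x)w|\le Lw^2,\qquad f(x,\cdot)\text{ is non-increasing on }[1-\kappa/L,\infty). \tag{3.1}$$

Besides the comparison principle and the Feynman–Kac formula, we use two standard facts. The process $X$ generated by $\Delta$ satisfies, for every $M\ge1$,
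$$P_x\Big(\sup_{s\le t}|X_s-x|\ge r\Big)\le C_Me^{C_Mt-Mr}. \tag{3.2}$$
If $\phi\ge0$ solves $\partial_t\phi=\Delta\phi+V(t,x)\phi$ for $t>0$, with $|V|\le L$, then Harnack's inequality gives
$$\phi(s,x)\le C_K\,\phi(t,y)\qquad\text{for }1\le s\le t\le s+K, \tag{3.3}$$
provided that either $x=y$, or $|x-y|\le K$ and $t\ge s+1$.

## 4. Deterministic estimates

This section uses only (REA). It also applies to reactions that are merely measurable in $x$.

### 4.1. Growth and passage times

Let $\psi(x)=\frac12\prod_i\cos(\pi x_i/2R)$ for $|x|_\infty\le R$, and $\psi=0$ elsewhere. We fix the integer $R$ so large that $\Delta\psi\ge-\kappa\psi/4$, in the weak sense on $\mathbb R^d$.

**Lemma 4.1.** *Let $w$ solve (2.1), and let $t\ge1$ and $\eta\in(0,\frac12]$. If $w(t,x)\ge\eta$, then $w(s,y)\ge1-\eta$ for all $s\ge t+C(|x-y|+\ln(1/\eta))$.*

*Proof.* We have $f\ge\kappa w/2$ for $w\le1/2$. Hence $(ae^{\kappa s/4}\wedge1)\,\psi(\cdot-y)$ is a subsolution for every $a>0$. By (3.3), $w(t+1,\cdot)\ge c\,w(t,x)\psi(\cdot-y)$ when $|x-y|\le1$. Therefore
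$$w(s,y)\ge\min\{ce^{\kappa(s-t)/4}w(t,x),\ 1/2\},\qquad s\ge t+1,\ |x-y|\le1. \tag{4.1}$$
Iterating gives $w(s,y)\ge1/2$ for $s\ge t+C(|x-y|+\ln(1/\eta))$. In this region, $1-w$ is a subsolution of $\partial_t\phi=\Delta\phi-\kappa\phi/2$. If $s$ exceeds the threshold by $h$, the Feynman–Kac formula and (3.2) give $1-w(s,y)\le Ce^{-ch}$. ∎

For non-empty $A\subset\mathbb Z^d$, let $w^A$ be the solution with initial condition $\psi_A=\max_{a\in A}\psi(\cdot-a)$. Each $\psi(\cdot-a)$ is a subsolution, so $w^A$ is non-decreasing in time. Thus Lemma 4.1 applies to $w^A$ for all $t\ge0$. For $x\in\mathbb Z^d$, define
$$T(A,x)=\inf\{t\ge0:w^A(t,x)\ge1/2\},\qquad\Theta_t(A)=\{x\in\mathbb Z^d:T(A,x)\le t\}.$$
Then $T$ is non-increasing in $A$, and $\Theta_0(A)=A$. We write $T(y,x)=T(\{y\},x)$.

Let $T_r(A,x)\in[0,\infty]$ be the passage time from $A\cap B(x,r)$ to $x$ when $f$ is replaced by $\kappa w(1-w)$ outside $B(x,r)$.

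**Lemma 4.2.** *There are constants $c,C,C_1$ such that:*

*(a) $c\operatorname{dist}(x,A)-C\le T(A,x)\le C\operatorname{dist}(x,A)$.*

*(b) $T(A,x)\le t+T(\Theta_t(A),x)+C$. In particular, $T(A,x)\le T(A,y)+T(y,x)+C$.*

*(c) $T\le T_r$, and $T_r(A,x)\le T(A,x)+C$ if $r\ge C_1(T(A,x)+1)$.*

*(d) If $r$ is as in (c) and $A\cap B(x,r)\subset (A')^{[h]}$, then $T(A',x)\le T(A,x)+C(h+1)$.*

*Proof.* Lemma 4.1 gives the upper bound in (a). It also gives $w^A(t+C,\cdot)\ge\psi_{\Theta_t(A)}$, which proves (b).

The first part of (c) is the comparison principle. The two solutions in (c) have the same reaction and initial condition on $B(x,r-C)$. By the Feynman–Kac formula and (3.2), they differ at $(t,x)$ by at most $Ce^{Ct-r}$. For $t=T(A,x)$ and $C_1$ large, this is at most $1/4$, and Lemma 4.1 completes (c).

The lower bound in (a) follows because $T_r=\infty$ when $r<\operatorname{dist}(x,A)$. Finally, (d) follows from (a)–(c). ∎

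### 4.2. The time derivative

**Lemma 4.3.** *(a) For $\rho\in(0,\frac12]$ there are $c_\rho,C_\rho>0$ such that*
$$\partial_tw^A(t,x)\ge c_\rho\,w^A(t,x)\qquad\text{whenever }t\ge C_\rho\text{ and }w^A(t,x)\le1-\rho.$$

*(b) Let $w$ take values in $[0,1]$. Suppose that outside $Q_A$ it solves (2.1) and satisfies $w(0,\cdot)\le\psi_A$. Then, for $N\ge2$ and $t\le N$,*
$$w(t,\cdot)\le2w^A(t+C\ln N,\cdot).$$
*If $d=1$ and $A=\{k\}$, the hypotheses and the conclusion may both be restricted to the right of $k$.*

*Proof.* (a) Take $K=K(\rho)$ large and $t\ge K+1$. If $w^A(t-K,x)>\rho/2$, Lemma 4.1 gives $w^A(t,x)>1-\rho$, which is excluded. Hence (4.1) gives $w^A(t,x)\ge2w^A(t-K,x)$. The function $\partial_tw^A$ is a non-negative solution of the linear equation with potential $\partial_wf(x,w^A)$. By (3.3),
$$\tfrac12w^A(t,x)\le\int_{t-K}^t\partial_sw^A(s,x)\,ds\le KC_K\,\partial_tw^A(t,x).$$

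(b) Put $\eta=1/N$ and $W(t)=w^A\big((1+M\eta)t+M\ln N\big)$, with $M$ large. Write $\dot W$ for $\partial_tw^A$ at the same argument. The function $V=(1+\eta)W$ is at least one on $Q_A$ by Lemma 4.1, and
$$\partial_tV-\Delta V\ge f(x,W)+M\eta\dot W.$$
Where $W\ge1-\kappa/L$, the right-hand side is at least $f(x,V)$ by (3.1). Elsewhere, $f(x,V)-f(x,W)\le L\eta W\le M\eta\dot W$ by (a). Thus $V$ is a supersolution, and $w\le V$. ∎

Lemmas 4.1 and 4.3(b) reduce our theorems to statements about $T$.

**Corollary 4.4.** *Let $w$ solve (2.1) with $\theta\mathbf 1_{Q_A}\le w(0,\cdot)\le\mathbf 1_{Q_{A'}}$, and let $t\le N$. On $Q_x$ we have $w(t,\cdot)\ge1-1/N$ if $t\ge T(A,x)+C\ln N$, and $w(t,\cdot)\le1/N$ if $t\le T(A',x)-C\ln N$.*

## 5. The front of the PAM

### 5.1. Time constants

Since $\xi\ge\kappa$, inequality (4.1) holds for non-negative solutions of the PAM without the cap $1/2$. Consequently,
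$$\underline u(t;y,x):=\inf_{Q_x}u^y(t,\cdot)\ge2\qquad\text{for }t\ge C(|x-y|+1). \tag{5.1}$$
By comparison, we also have
$$\underline u(t+s;y,z)\ge\underline u(t;y,x)\,\underline u(s;x,z). \tag{5.2}$$
Thus $\overline T$ is subadditive. By (5.1) and (3.2), it lies between $c|x-y|-C$ and $C|x-y|+C$.

Lemma A.1 associates norms $\mu$ and $\overline\mu$ to $T$ and $\overline T$. We take this as the definition of $\mu$, and verify (2.4) in Section 7.3.

**Lemma 5.1.** *We have $\mu\le\overline\mu$.*

*Proof.* Fix $x\in\mathbb Z^d\setminus\{0\}$. At time $t_1=\overline T(0,x)+C\le C|x|$, we have $u^0\ge2$ on $Q_x$. The solution $w$ of (2.1) with initial condition $\eta\mathbf 1_{Q_0}$ is at most $\eta e^{Lt}$. By (3.1), there is therefore a small deterministic $\eta=\eta(x)$ for which
$$w(t_1,\cdot)\ge\tfrac12\eta\,u^0(t_1,\cdot)\ge\eta\mathbf 1_{Q_x}.$$
Iterating this and then using Lemma 4.1 yields
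$$T(0,kx)\le\sum_{i=1}^k\big(\overline T((i-1)x,ix)+C\big)+C\ln(1/\eta).$$
Hence $\mu(x)\le\mathbb E\overline T(0,x)+C$. Replace $x$ by $nx$, divide by $n$, and let $n\to\infty$. ∎

**Lemma 5.2.** *For every $\varepsilon>0$, $\ \mathbb P\big(T(0,x)>(1+\varepsilon)\mu(x)\big)\le Ce^{-c|x|}$.*

*Proof.* Fix $m$ large. Round equally spaced points of the segment $[0,x]$ to lattice points $0=x_0,\dots,x_J=x$, with gaps between $m$ and $3m$. By Lemma 4.2,
$$T(0,x)\le\sum_{i=1}^J\big(T_{Cm}(x_{i-1},x_i)+C\big).$$
By Lemma A.1, the right-hand side has mean at most $(1+\varepsilon/2)\mu(x)$ if $m$ is large. The summands are bounded and finitely dependent, so Hoeffding's inequality applies. ∎

### 5.2. A large deviation bound

**Proposition 5.3.** *For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that, with probability at least $1-Ce^{-c|x|}$,*
$$u^0(t,\cdot)\le e^{-\delta t-\delta|x|}\ \text{ on }Q_x\qquad\text{for all }t\le(1-\varepsilon)\overline\mu(x).$$

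*Proof. Step 1: the growth rate.* By (5.2), the limit
$$\lambda_0=\lim_{t\to\infty}t^{-1}\ln\underline u(t;y,y)$$
exists and equals the supremum over $t$. By (5.1), it is positive and independent of $y$. It is therefore almost surely constant. Since the PAM semigroup is symmetric, (3.3) gives, for $t\ge1$,
$$\|u^y(t,\cdot)\|_2^2=\int_{Q_y}u^y(2t,\cdot)\le C\underline u(2t+1;y,y)\le Ce^{2\lambda_0t}.$$
Using (3.3) again, together with (3.2), we obtain
$$u^y(t,x)\le C\min\{e^{\lambda_0t},\ e^{Ct-|x-y|}\},\qquad t\ge0. \tag{5.3}$$

*Step 2: Green functions.* For $\lambda>\lambda_0$, put
$$G(y,x)=\int_0^\infty e^{-\lambda t}u^y(t,x)\,dt=E_x\Big[\int_0^\infty e^{\int_0^t(\xi(X_s)-\lambda)ds}\,\mathbf 1_{Q_y}(X_t)\,dt\Big],$$
and let $a=-\ln G$. By (5.1) and (5.3),
$$c|x-y|-C\le a(y,x)\le C|x-y|+C.$$
For $x'\in Q_x$ and $t\ge0$, we have
$$C^{-1}G(y,x)\le G(y,x')\le CG(y,x),\qquad u^y(t,x')\le Ce^{\lambda t}G(y,x). \tag{5.4}$$
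Indeed, times $t\ge1$ are covered by (3.3). For $t\le1$, (3.2) shows that $u^y(t,x')$ decays superexponentially in $|x-y|$.

Let $\tau$ be the hitting time of $Q_x$, and set $q=E_z[e^{\int_0^\tau(\xi(X_s)-\lambda)ds};\tau<\infty]$. The strong Markov property gives $G(x,z)\le Cq$ and $G(y,z)\ge cqG(y,x)$. Hence
$$a(y,z)\le a(y,x)+a(x,z)+C.$$
Let $\alpha_\lambda$ be the norm that Lemma A.1 associates to $a$.

*Step 3: a lower tail bound.* We claim that, for every $\eta\in(0,1)$,
$$\mathbb P\big(a(0,x)\le(1-\eta)\alpha_\lambda(x)\big)\le Ce^{-c|x|}. \tag{5.5}$$
Fix $m$ large. For $|z|>2m$, start $X$ at $z$ and stop it on leaving $B(z,m)$. It has not yet visited $Q_0$, and it lies in one of at most $Cm^d$ cubes $Q_{z'}$ with $\big||z'-z|-m\big|\le C$. Since $G(z',\cdot)\ge c$ on $Q_{z'}$, the Feynman–Kac weight of the paths stopped in $Q_{z'}$ is at most $CG(z',z)$. Thus, for one such $z'$,
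$$a(0,z)\ge a(0,z')+a(z',z)-C\ln m. \tag{5.6}$$

Iterate this from $z_0=x$ until reaching a point $z_J$ with $|z_J|\le2m$. Each step lowers $a(0,\cdot)$ by at least $cm$, so $J\le C|x|/m$. Since $a(0,\cdot)$ is Lipschitz on $\mathbb Z^d$, we also get $|z_i-z_j|\ge cm|i-j|$. Therefore each box of the grid of mesh $m$ contains a number of the $z_i$ that is bounded independently of $m$.

Let $G'(z',z)$ be the part of $G(z',z)$ accumulated before $X$ leaves $B(z,Mm)$. For $M$ large, independently of $m$, we have $G\le2G'$ for the pairs above. Indeed, times beyond a large multiple of $m$ are negligible by (5.3), and earlier exits are negligible by (3.2).

Call a box *good* if, for all $z$ in it and all $z'$ as above,
$$-\ln\big(2G'(z',z)\big)-C\ln m\ge(1-\eta/2)\,\alpha_\lambda(z-z').$$
The boxes are finitely dependent, with a range that does not depend on $m$. By Lemma A.1, the probability $p_m$ that a box is bad tends to zero.

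There are at most $C^{|x|/m}$ possible sequences of boxes. The probability that one of them has $\eta'|x|/m$ or more bad entries is at most $(Cp_m^{c\eta'})^{|x|/m}$. For given $\eta'>0$, this is exponentially small once $m$ is large. Outside this event, summing (5.6) gives
$$a(0,x)\ge(1-\eta/2)\alpha_\lambda(x)-C\eta'|x|-Cm.$$
Choosing $\eta'$ small proves (5.5).

*Step 4: duality.* We claim that
$$\overline\mu=\sup_{\lambda>\lambda_0}\alpha_\lambda/\lambda. \tag{5.7}$$
The inequality "$\ge$" follows from (5.4). Both sides are then finite, convex and homogeneous, so it suffices to prove "$\le$" at $x\in\mathbb Z^d\setminus\{0\}$.

By (5.2) and Kingman's theorem,
$$g(t)=\lim_{k\to\infty}k^{-1}\ln\underline u(kt;0,kx)$$
exists almost surely and in $L^1$. It is deterministic and concave, and satisfies $g(t+s)\ge g(t)+\lambda_0s$. If $g(t)>0$, then $\overline\mu(x)\le t$. If $t>\overline\mu(x)$, then $g(t)\ge0$ by (5.1) and (5.2). So $\overline\mu(x)$ is the unique zero of $g$.

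Fix $t\in(0,\overline\mu(x))$, and let $\lambda_1\ge\lambda_0$ be the slope of a supporting line of $g$ at $t$. For $\lambda>\lambda_1$, Laplace's method gives
$$-\alpha_\lambda(x)\le\sup_{s>0}\big(g(s)-\lambda s\big)\le g(t)-\lambda_1t.$$
To justify the first inequality, note that times below $1$ or above a large multiple of $k$ contribute negligibly to $G(0,kx)$, by (3.2) and (5.3). The other times can be rounded up to a grid whose mesh is a small multiple of $k$, because $u^0(s,kx)\le\underline u(s';0,kx)$ for $s\ge1$ and $s'\ge s+C$.

As $g(t)<0$, we get $\alpha_\lambda(x)>\lambda t$ for $\lambda$ close to $\lambda_1$. This proves (5.7).

*Conclusion.* By (5.7) and compactness of the sphere, there are finitely many values of $\lambda$ such that every $x$ satisfies $\alpha_\lambda(x)\ge\lambda(1-\varepsilon/4)\overline\mu(x)$ for one of them. Apply (5.5) with $\eta=\varepsilon/4$. Outside the exceptional event, (5.4) gives $u^0(t,\cdot)\le Ce^{-\lambda\varepsilon\overline\mu(x)/2}$ on $Q_x$ for all $t\le(1-\varepsilon)\overline\mu(x)$. The proposition follows by taking $\delta$ small. ∎

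## 6. The front forgets its leading edge

Fix $\varepsilon\in(0,1]$ and put $\nu=\overline\mu/(1+\varepsilon/2)$. Under (PUSH) we also allow $\varepsilon=0$, and then put $\nu=(\mu+\overline\mu)/2$. In both cases, using Lemma 5.1,
$$\mu<(1+\varepsilon)\nu\quad\text{and}\quad\nu<\overline\mu\qquad\text{on }\mathbb R^d\setminus\{0\}.$$
The leading edge emitted in the past may still create new colonies. To account for these, define
$$T^*(A,x)=\min_{y\in\mathbb Z^d}\big(T(A,y)+\nu(x-y)\big),\qquad\Theta_s^*(A)=\{x:T^*(A,x)\le s\}.$$
Note that $T^*\le T$ and $\Theta^*_0(A)=A$.

**Proposition 6.1.** *W.o.p., for all non-empty $A\subset B(0,N)$ and all $x,s$ with $0\le s\le T^*(A,x)\le N$,*
$$T(\Theta^*_s(A),x)\le(1+\varepsilon)\big(T^*(A,x)-s\big)+C\ln^2N.$$

*Proof.* Let $N$ be large and put $D=\ln^2N$. By Lemma 5.2, Proposition 5.3 and a union bound, there is $\delta>0$ such that w.o.p., for all lattice points $x,y\in B(0,N^2)$,
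$$T(y,x)\le(1+\varepsilon)\nu(x-y)+D, \tag{6.1}$$
$$e^{\delta t}u^y(t,\cdot)\le N^{-d-4}\ \text{ on }Q_x\qquad\text{if }0\le t\le\nu(x-y)-D. \tag{6.2}$$
Only pairs with $|x-y|\ge cD$ enter the union bound, since both statements are automatic for the others. The rest of the proof is deterministic. Fix $A$ and $s$, and write $S=\Theta^*_s(A)$.

We first observe that, for $t\in[s,2N]$,
$$T(A,y)\le s\ \text{ and }\ T(A,y)+\nu(x-y)\le t\quad\Longrightarrow\quad T(S,x)\le(1+\varepsilon)(t-s)+2D. \tag{6.3}$$
Indeed, near the segment $[y,x]$ there is a lattice point $y'$ with $\nu(y'-y)\le s-T(A,y)$ and $\nu(x-y')\le t-s+C$. Then $y'\in S$, and we apply (6.1) to $y'$ and $x$.

The main claim is that
$$T(S,y)\le(1+\varepsilon)\big(T(A,y)-s\big)+CD\qquad\text{if }s\le T(A,y)\le N. \tag{6.4}$$
For $s\le D$ this follows from $A\subset S$. So assume $s_0:=s-D>0$, and put $\rho=\min\{\delta/(2L),\,\kappa/L,\,1/4\}$.

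*The linear part.* Let $z$ solve
$$\partial_tz=\Delta z+(\xi+\delta)z+L\,\mathbf 1_{\{t\le s_0,\ w^A\ge\rho\}},\qquad z(0,\cdot)=\psi_A.$$
By (3.1), $f(x,w)\le(\xi+\delta)w+L\mathbf 1_{\{w\ge\rho\}}$. Hence $w^A(s_0,\cdot)\le z(s_0,\cdot)$.

By Lemma 4.1, every cube $Q_y$ meeting $\{w^A(r,\cdot)\ge\rho\}$ has $y\in\Theta_{r+D}(A)$. The same holds, with $r=0$, for cubes meeting the support of $\psi_A$. For $t\in[s_0,N]$, Duhamel's formula therefore gives
$$z(t,\cdot)\le\sum_{y\in\Theta_D(A)}e^{\delta t}u^y(t,\cdot)+L\int_0^{s_0}\sum_{y\in\Theta_{r+D}(A)}e^{\delta(t-r)}u^y(t-r,\cdot)\,dr.$$
All these $y$ lie in $B(0,CN)$.

Suppose that $z(t,\cdot)>N^{-2}$ somewhere on $Q_x$. Then some summand, with parameters $(r,y)$, exceeds $N^{-d-4}$ there. This forces $|x|\le CN$ by (3.2), and then $\nu(x-y)\le t-r+D$ by (6.2). Thus $T(A,y)\le s$ and $T(A,y)+\nu(x-y)\le t+2D$. By (6.3),
$$T(S,x)\le(1+\varepsilon)(t-s_0)+4D.$$
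Define
$$W(t)=w^S\big((1+\varepsilon+N^{-1})(t-s_0)+5D\big).$$
By Lemma 4.1, we have shown that on $[s_0,N]\times\mathbb X$,
$$z>N^{-2}\quad\Longrightarrow\quad W\ge1-\rho. \tag{6.5}$$

*The supersolution.* For $t>s_0$, with $\dot W\ge0$ denoting $\partial_tw^S$ at the argument above,
$$(\partial_t-\Delta)(W+z)\ge f(x,W)+N^{-1}\dot W+(\xi+\delta)z.$$
The right-hand side is at least $f(x,W+z)$ in each of the following three cases.

- If $W\ge1-\rho$, then $f(x,W+z)\le f(x,W)$ by (3.1).
- If $W\le\rho$, then $z\le N^{-2}$ by (6.5). Hence $f(x,W+z)-f(x,W)\le(\xi+2L\rho)z\le(\xi+\delta)z$.
- If $\rho<W<1-\rho$, then $f(x,W+z)-f(x,W)\le LN^{-2}$ by (6.5). By Lemma 4.3(a), $N^{-1}\dot W\ge c_\rho\rho N^{-1}$, which is larger.

Consequently $w^A\le W+z$ on $[s_0,N]\times\mathbb X$. At $t=T(A,y)$, this and (6.5) give $W(t,y)\ge1/4$. Lemma 4.1 now proves (6.4).

To finish, let $y$ attain the minimum defining $T^*(A,x)$. If $T(A,y)\le s$, use (6.3). Otherwise, combine (6.4), (6.1) and Lemma 4.2(b). ∎

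**Corollary 6.2.** *W.o.p., for all non-empty $A\subset\mathbb Z^d$, all $|x|\le N$ and all $0\le s\le T(A,x)\le N$,*
$$T(\Theta_s(A),x)\le(1+\varepsilon)T(A,x)-s+C\ln^2N.$$

*Proof.* By Lemma 4.2(c), we may replace $A$ by $A\cap B(0,CN)$ and apply Proposition 6.1 at scale $CN$. The case $s\le2D$ is trivial. Otherwise put $s'=(s-2D)/(1+\varepsilon)$. By (6.1) and Lemma 4.2(b), $\Theta^*_{s'}(A)\subset\Theta_s(A)$. If $T^*(A,x)\le s'$, the left-hand side of the claim is zero. If not, the proposition gives the claim. ∎

## 7. Planar fronts and homogenization

We write $\Pi(e,b)=\{y\in\mathbb Z^d:y\cdot e\le b\}$.

### 7.1. A growth model with finite range

Let $\ell_0$ be a large constant. For $\ell\ge\ell_0$, put $r=C_1(\ell+1)$ and
$$\Phi(A)=\Phi_\ell(A)=\{x:T_r(A,x)\le\ell\},\qquad K(A,x)=\min\{j\ge0:x\in\Phi^j(A)\}.$$
The map $\Phi$ is monotone. Whether $x\in\Phi(A)$ depends only on $A$ and $f$ in $B(x,r)$. By Lemma 4.2,
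$$A^{[c\ell]}\subset\Theta_{\ell-C}(A)\subset\Phi(A)\subset\Theta_\ell(A)\cap A^{[r]}. \tag{7.1}$$
In particular, $K(A,x)$ changes by at most $C$ when $x$ is moved by $\ell$, or when $A$ is replaced by $A^{[4r]}$.

**Lemma 7.1.** *There are numbers $\beta_\ell(e)\in[0,C]$ such that, for real $m\ge1$ and $k\in[0,m]$,*
$$\mathbb P\Big(\big|K(\Pi(e,-k\ell),0)-k\beta_\ell(e)\big|>Cm^{3/5}\Big)\le Ce^{-cm^{1/5}}.$$

*Proof. Concentration.* Let $\operatorname{dist}(x,A)\le Cm\ell$, so that $K=K(A,x)\le Cm$. By locality we may assume that $A$ is finite. Put $S_j=\Phi^j(A)$.

For deterministic $S$, the event $\{S_j=S\}$ is determined by $f$ within distance $2r$ of $S$: one runs the model as long as it stays inside $S$. Let $\mathcal G_j$ record $S_j$ and this part of $f$. These $\sigma$-fields increase with $j$.

On $\{S_j=S\}$ we have
$$K=K\wedge j+K(S,x)=K\wedge j+K(S^{[4r]},x)+O(1).$$
The variable $K(S^{[4r]},x)$ depends only on $f$ at distance at least $3r$ from $S$. By (ENV),
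$$\mathbb E[K\mid\mathcal G_j]=K\wedge j+F(S_j)+O(1),\qquad\text{where }F(S)=\mathbb EK(S,x).$$
Since $S_j\subset S_{j+1}\subset S_j^{[r]}$, this martingale has bounded increments. It starts at $\mathbb EK+O(1)$ and equals $K$ after $Cm$ steps. Azuma's inequality gives
$$\mathbb P\big(|K-\mathbb EK|>m^{3/5}\big)\le Ce^{-cm^{1/5}}. \tag{7.2}$$

*Near additivity.* The function $h(k)=\mathbb EK(\Pi(e,-k\ell),0)$ is non-decreasing. For $k,k'\ge1$, put $m=k+k'$ and
$$\Pi=\Pi(e,-m\ell),\qquad\Pi'=\Pi(e,-k'\ell).$$
Choose $B=B(0,Cm\ell)$ so large that
$$K(\Pi'\cap B,0)=K(\Pi',0)=K(\Pi'\cup B^c,0).$$
By stationarity, $\mathbb EK(\Pi,y)$ is at most $h(k)$ for $y\in\Pi'$, and at least $h(k)$ for $y\notin\Pi'$.

Apply (7.2) on $\ell$-nets of $B\cap\Pi'$ and $B\setminus\Pi'$, which have $O(m^d)$ points. We obtain deterministic integers $j_\pm\ge0$, with $|j_\pm-h(k)|\le Cm^{3/5}$, such that with probability at least $1-C/m$,
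$$\Pi'\cap B\subset\Phi^{j_+}(\Pi),\qquad\Phi^{j_-}(\Pi)\subset\Pi'\cup B^c. \tag{7.3}$$
On this event, $j_-\le K(\Pi,0)-K(\Pi',0)\le j_+$. Taking expectations,
$$|h(k+k')-h(k)-h(k')|\le Cm^{3/5}.$$
Lemma A.2 and (7.2) complete the proof. ∎

### 7.2. Existence of planar speeds

Define
$$\beta(e)=\limsup_{b\to\infty}b^{-1}\,\mathbb ET(\Pi(e,-b),0),\qquad v(e)=1/\beta(e).$$
By Lemma 4.2(d), for $b,b'\in[0,N]$,
$$\big|T(\Pi(e,-b),0)-T(\Pi(e',-b'),0)\big|\le C\big(1+|b-b'|+N|e-e'|\big). \tag{7.4}$$
Together with Lemma 4.2(a), this shows that $\beta$ and $v$ are positive and Lipschitz.

**Proposition 7.2.** *For every $\eta>0$, w.o.p.,*
$$\big|T(\Pi(e,b),x)-\beta(e)(x\cdot e-b)\big|\le\eta N \tag{7.5}$$
*for all $e$, all $|x|\le N^3$ and all $b$ with $0\le x\cdot e-b\le N$.*

*Proof.* By stationarity, (7.4) and a union bound, it suffices to treat $x=0$ and one direction $e$, with a probability bound that is uniform in $b$.

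By (7.1) and Lemma 4.2(b), $\Phi(\Theta_t(A))\subset\Theta_{t+\ell+C}(A)$. Therefore
$$T(A,x)\le(\ell+C)K(A,x).$$
Taking expectations for fixed $\ell$ gives $\beta\le(1+C/\ell)\beta_\ell$.

Now take $\ell=\sqrt N$ and $\varepsilon>0$, and apply Proposition 6.1 at scale $CN$. With (7.1), it gives
$$\Theta^*_{s+h}(A)\subset\Phi(\Theta^*_s(A)),\qquad h=\frac{\ell-C\ln^2N}{1+\varepsilon},$$
for $A\subset B(0,CN)$ and $s\le CN$. Hence $K(A,0)\le T(A,0)/h+1$ for such $A$.

We truncate the half-space by Lemma 4.2(c), and use Lemma 7.1 with $m=\sqrt N$. For each $b\in[0,N]$ we find that w.o.p.
$$\frac{b\beta_\ell}{1+\varepsilon}-CN^{4/5}\le T(\Pi(e,-b),0)\le b\beta_\ell+CN^{4/5}.$$
Taking expectations at $b=N$ gives $\limsup_N\beta_{\sqrt N}\le(1+\varepsilon)\beta$. As $\varepsilon$ is arbitrary, $\beta_{\sqrt N}\to\beta$, and (7.5) follows. ∎

### 7.3. Proof of Theorem 2.1 and Corollary 2.2 (homogenization)

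By the Borel–Cantelli lemma, almost surely Corollary 6.2 and Proposition 7.2 hold for all rational $\varepsilon,\eta\in(0,1]$ and all large $N$. Fix such an environment. Part (a) of the theorem follows from (7.5) and Corollary 4.4. Points with $x\cdot e\ge Ct$ are covered by Lemma 4.2(a).

For part (b), let $\Gamma$ be closed and non-empty. Let $A_n\subset\mathbb Z^d$ satisfy $\operatorname{dist}(\cdot,A_n/n)\to\operatorname{dist}(\cdot,\Gamma)$. By Lemma 4.2, every subsequence of the functions
$$x\mapsto n^{-1}T(A_n,\lfloor nx\rfloor)$$
has a locally uniformly convergent subsequence. Any limit $\mathcal T$ is Lipschitz and comparable to $\operatorname{dist}(\cdot,\Gamma)$. We show that $\mathsf H(\nabla\mathcal T)=1$ off $\Gamma$ in the viscosity sense.

Fix $x_0\notin\Gamma$. Below, $M$ is large and $\eta$ is small. Then $h$ is taken small, and finally $n\to\infty$ along the subsequence. Put
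$$S=\Theta_{n(\mathcal T(x_0)-h)}(A_n).$$
By Lemma 4.2(b) and Corollary 6.2, in which $\varepsilon$ is arbitrary,
$$T(S,\lfloor nx_0\rfloor)=nh+o(n). \tag{7.6}$$

Suppose that $\mathcal T(y)\le\mathcal T(x_0)+p\cdot(y-x_0)+o(|y-x_0|)$. We must show $\mathsf H(p)\le1$, so we may assume $p\ne0$. The set $S$ contains all lattice points $ny$ with
$$|y-x_0|\le Mh,\qquad p\cdot(y-x_0)\le-(1+\eta)h.$$
By Lemma 4.2(d), (7.5) and (7.6),
$$h\le(1+\eta)h\,\beta(p/|p|)/|p|.$$
Letting $\eta\to0$ gives $\mathsf H(p)\le1$.

Suppose instead that $\mathcal T(y)\ge\mathcal T(x_0)+p\cdot(y-x_0)+o(|y-x_0|)$. Then every $ny\in S$ with $|y-x_0|\le Mh$ satisfies
$$p\cdot(y-x_0)\le-(1-\eta)h.$$
Such points exist by (7.6) and Lemma 4.2(a), so $p\ne0$. Lemma 4.2(d), (7.5) and (7.6) now give $(1-\eta)h\,\beta(p/|p|)/|p|\le h$. Thus $\mathsf H(p)\ge1$.

For uniqueness, note that by homogeneity of $\mathsf H$, the function $V=1-e^{-\mathcal T}$ is a bounded Lipschitz viscosity solution of
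$$V+\mathsf H(\nabla V)=1\ \text{ off }\Gamma,\qquad V=0\ \text{ on }\Gamma.$$
For continuous $\mathsf H$, this problem has at most one bounded uniformly continuous viscosity solution [CL]. Hence the whole sequence converges.

Apply this with $\Gamma=\overline G$ to both
$$A_n=\{a:Q_a\subset nG\}\quad\text{and}\quad A_n=\{a:Q_a\cap nG\ne\emptyset\}.$$
Corollary 4.4 then gives part (b).

For Corollary 2.2, take $\Gamma=\{0\}$, and let $A_n$ be either $\{0\}$ or a fixed finite set whose cubes cover the support of $w(0,\cdot)$. The limit is $\mathcal T=\mu$. At a point $x\ne0$ of differentiability, $p=\nabla\mu(x)$ satisfies $\mathsf H(p)=1$. By homogeneity,
$$\mu(x)=p\cdot x=x\cdot e/v(e),\qquad e=p/|p|.$$
Conversely, $T(0,x)\ge T(\Pi(e,0),x)$ gives $\mu(x)\ge x\cdot e/v(e)$ for all $e$. This proves (2.4) almost everywhere, and by continuity everywhere. ∎

### 7.4. Proof of Theorem 2.3 (fluctuations of pushed fronts)

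Assume (PUSH), so that Corollary 6.2 holds with $\varepsilon=0$. Put $\Lambda=\ln^3N$.

**Lemma 7.3.** *For every $p\ge2$, non-empty $A\subset B(0,N)$ and $|x|\le N$,*
$$\|T(A,x)-\mathbb ET(A,x)\|_p\le C_p\sqrt{N\Lambda}.$$

*Proof.* We first approximate $\Theta_t(A)$ by a set that can be found without looking far ahead of it. Fix a small $c_*>0$. For large $t$, choose $\ell_1,\dots,\ell_J\ge\ell_0$ with
$$\sum_j\ell_j=t,\qquad J\le C\ln t,\qquad\ell_j\le c_*\sum_{i>j}\ell_i+2\ell_0.$$
Such a sequence is obtained by letting the lengths grow geometrically, starting from the last one. Put
$$\Psi_t=\Phi_{\ell_J}\circ\dots\circ\Phi_{\ell_1}(A).$$
Step $j$ inspects $f$ within distance $C\ell_j$ of the current set. The later steps enlarge that set by at least $c\sum_{i>j}\ell_i$. If $c_*$ is small, everything inspected is therefore within distance $C$ of $\Psi_t$.

Let $S_0=A$ and $S_j=\bigcup_{i=1}^j\Psi_{i\Lambda}$. The event $\{S_j=S\}$ is determined by $f$ within distance $C$ of $S$. Let $\mathcal G_j$ record $S_j$ and that part of $f$, and put $j_*=\min\{j:x\in S_j\}$. Then $j_*\le CN/\Lambda$.

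Let $\mathcal E$ be the event of Corollary 6.2 at a large multiple of $N$. On $\mathcal E$, each application of a map $\Phi_\ell$ gains or loses at most $C\ln^2N$ in time, by (7.1) and Lemma 4.2(b). Hence, for $j\le CN/\Lambda$,
$$\Theta_{(j-C)^+\Lambda}(A)\subset S_j\subset\Theta_{(j+C)\Lambda}(A).$$
Using Corollary 6.2 and Lemma 4.2 once more, we get on $\mathcal E$
$$S_{j+1}\subset S_j^{[C\Lambda]},\qquad T(A,x)=\Lambda\,(j_*\wedge j)+T(S_j,x)+O(\Lambda). \tag{7.7}$$

By Lemma 4.3(b), changing the reaction on $Q_S$ changes $T(S,x)$ by $O(\ln N)$. Applying this to a bounded enlargement of $S$, and using (ENV), we obtain
$$\mathbb E[T(S_j,x)\mid\mathcal G_j]=F(S_j)+O(\ln N),\qquad\text{where }F(S)=\mathbb ET(S,x).$$
Also, $|F(S^{[h]})-F(S)|\le C(h+1)$ by Lemma 4.2(d).

All these quantities are bounded by $CN$, and $\mathcal E$ holds w.o.p. So (7.7) shows that the martingale $\mathbb E[T(A,x)\mid\mathcal G_j]$ has increments of size $O(\Lambda)$ in $L^p$. Up to errors of the same size, it starts at $\mathbb ET(A,x)$ and reaches $T(A,x)$ after $CN/\Lambda$ steps. Burkholder's inequality proves the lemma. ∎

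We now repeat the near additivity argument of Lemma 7.1 for $h(b)=\mathbb ET(\Pi(e,-b),0)$. Fix $\gamma\in(\frac12,1)$. For $b,b'\ge1$, put
$$m=b+b',\qquad\Pi=\Pi(e,-m),\qquad\Pi'=\Pi(e,-b'),\qquad B=B(0,Cm).$$
By Lemma 7.3, applied to a truncation of $\Pi$, there are $s_\pm=h(b)+O(m^\gamma)$ such that w.o.p. (7.3) holds with $\Theta_{s_\pm}$ in place of $\Phi^{j_\pm}$. Lemma 4.2(b),(d) and Corollary 6.2 then give
$$s_--C\ln^2m\le T(\Pi,0)-T(\Pi',0)\le s_++C.$$
By Lemma A.2, $h(b)=\beta(e)b+O(b^\gamma)$, uniformly in $e$. Combining this with Lemma 7.3, (7.4) and a union bound over a net of polynomial size, we conclude:
$$\text{for every }\gamma>\tfrac12,\text{ Proposition 7.2 holds with }N^\gamma\text{ in place of }\eta N. \tag{7.8}$$
Theorem 2.3 follows from the Borel–Cantelli lemma and Corollary 4.4. ∎

## 8. Proof of Theorem 2.4 (invariance principle)

The law of the medium is now invariant under reflection, so $\mu$ and $\overline\mu$ are even. Thus case (a) is exactly (PUSH). By Lemmas 4.1 and 4.3(b),
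$$0\le T(k,n)-T(\mathbb Z_{\le k},n)\le C\ln N\qquad\text{for }0\le n-k\le N. \tag{8.1}$$

It suffices to show that
$$Z_N(r)=N^{-1/2}\big(T(0,\lfloor Nr\rfloor)-Nr/v\big) \tag{8.2}$$
converges in distribution to a Brownian motion of some variance $\varsigma^2$. Indeed, by (8.1) and Corollary 4.4, the level $1/2$ is crossed at $k$ only at times $T(0,k)+O(\ln N)$. With Lemma 4.2(a) and the asymptotic equicontinuity of $Z_N$, this gives
$$N^{-1/2}\big(m(Nt)-vNt\big)=-vZ_N(vt)+o(1)$$
locally uniformly in probability. Hence $\sigma=v^{3/2}\varsigma$. By rescaling $N$, it is enough to consider $r\in[0,1]$.

### 8.1. Pushed fronts

We first show that w.o.p.
$$|T(j,n)-T(j,k)-T(k,n)|\le C\ln^2N\qquad\text{for all }0\le j\le k\le n\le N. \tag{8.3}$$
The upper bound on $T(j,n)$ is Lemma 4.2(b). For the lower bound, let $j<k$ and put $s_*=\min_{y\ge k}T(j,y)$. For $s<s_*$ we have $\Theta_s(\{j\})\subset\mathbb Z_{\le k}$. Corollary 6.2 and (8.1) therefore give
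$$T(k,y)\le T(j,y)-s_*+C\ln^2N,\qquad k\le y\le CN.$$
For the minimizing $y$, this yields $y-k\le C\ln^2N$, and hence $T(j,k)\le s_*+C\ln^2N$. Taking $y=n$ now proves (8.3).

Next we make the pieces independent. Apart from two end intervals of bounded length, $[k,n]$ can be divided into $O(\ln(2+n-k))$ intervals, each much shorter than its distance to $\{k,n\}$. We do this in a translation covariant way. For each such interval $[a,b]$, Lemma 4.2(c) gives
$$T(a,b)=T_{C(b-a)}(a,b)+O(1),$$
and the localized time depends only on $f$ in $(k,n)$. Let $\widetilde T(k,n)$ be the sum of these localized times. Then $0\le\widetilde T(k,n)\le C(n-k)$, and by (8.3), w.o.p.,
$$|T(k,n)-\widetilde T(k,n)|\le C\ln^3N\qquad\text{for all }0\le k\le n\le N.$$
In particular,
$$\big\|\widetilde T(0,2M)-\widetilde T(0,M)-\widetilde T(M,2M)\big\|_2\le C\ln^3(2M),$$
where the last two variables are i.i.d. Summing these errors along powers of two shows that, for such $M$,
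$$\mathbb E\widetilde T(0,M)=M/v+O(\ln^3M),\qquad M^{-1}\operatorname{Var}\widetilde T(0,M)\to\varsigma^2\in[0,\infty).$$

Let $M$ be a power of two of order $N^{3/4}$. By (7.8) and (8.1), w.o.p. all intervals in $[0,N]$ of length at most $M$ satisfy
$$|T(k,n)-(n-k)/v|\le N^{2/5}.$$
Together with (8.3), this shows that w.o.p., uniformly in $k\le N$,
$$T(0,k)-\frac kv=\sum_{i=1}^{\lfloor k/M\rfloor}\Big(\widetilde T\big((i-1)M,iM\big)-\mathbb E\widetilde T(0,M)\Big)+O(N^{2/5}).$$
The summands are i.i.d., bounded by $CN$, and w.o.p. of size $O(N^{2/5})$. Lindeberg's condition follows. The functional central limit theorem for triangular arrays gives the convergence of (8.2). If $\varsigma=0$, Kolmogorov's inequality gives it instead. ∎

### 8.2. Pulled fronts

We use the tilted walks of [CD], reflected so that they move to the left. Let $H_j$ be the hitting time of $j$ by $X$. For $\lambda>\operatorname{ess\,sup}\xi(0)$, put
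$$\gamma_i=-\ln E_i\Big[e^{\int_0^{H_{i-1}}(\xi(X_s)-\lambda)ds}\Big],\qquad\Sigma_k=\frac1\lambda\sum_{i=1}^k\gamma_i.$$
Let $\widetilde P$ be the law obtained by tilting each crossing from $i$ to $i-1$ by this exponential weight. Under $\widetilde P$, the crossing times $\tau_i$ are independent.

Since $v_0>v_c$, one can choose $\lambda$ so that the following holds [CD, Lemmas 4.2, 4.7, 6.3 and A.1, Claim 6.4, Proposition A.3].

1. $\mathbb E\Sigma_k=k/v_0$. The sequence $\Sigma_k-k/v_0$ satisfies the invariance principle with a variance $\varsigma^2>0$, and $v_0^{3/2}\varsigma=\overline\sigma_{v_0}$.
2. The $\widetilde P$-variances of the $\tau_i$ are uniformly bounded. For almost every medium, $\sum_{i\le k}(\tau_i-\widetilde E\tau_i)$ satisfies a non-degenerate invariance principle under $\widetilde P$.
3. The sequence $R_k=\Sigma_k-\sum_{i\le k}\widetilde E\tau_i$ satisfies the invariance principle under $\mathbb P$. Its increments are bounded and stationary, with exponentially decaying conditional expectations. In particular, $\mathbb E\max_{k\le N}R_k^2\le CN$, by martingale approximation and Doob's inequality.

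For $D\ge1$, define
$$\pi_N(D)=\widetilde P\Big(\max_{k\le N}\Big|\sum_{i\le k}\tau_i-\Sigma_k\Big|\le\frac D2\Big),\qquad Y_N=\inf_{D\ge1}\Big(D+\ln\frac N{\pi_N(D)}\Big).$$

**Lemma 8.1.** *We have $\mathbb EY_N=o(\sqrt N)$, and*
$$T(k,n)\le\Sigma_n-\Sigma_k+CY_N\qquad\text{for all }0\le k\le n\le N.$$

*Proof.* For $D=2\max_{k\le N}|R_k|+C\sqrt N$, Kolmogorov's inequality gives $\pi_N(D)\ge1/2$. Thus $Y_N/\sqrt N$ is bounded in $L^2$.

By item 3, the rescaled paths of $R$ are tight. Wiener measure gives uniformly positive mass to the $\eta$-balls centred in a compact set of paths starting at zero. By item 2, $1/\pi_N(\eta\sqrt N)$ is therefore tight as $N\to\infty$, for every $\eta>0$. Hence $Y_N/\sqrt N\to0$ in probability, and then in $L^1$.

For the second claim, let $k<n$ and $D\ge1$. Put
$$t=\Sigma_n-\Sigma_k+D,\qquad\eta=\frac{e^{-2\lambda D}}{2+Lt}.$$
Let $\underline w$ solve the equation with reaction $(\xi-Lw)w$ and initial condition $\eta\mathbf 1_{\{k\}}$. By (3.1), $\underline w\le w^{\{k\}}$. Also $\underline w\le\eta u^k$, so
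$$\underline w(s,x)\le\eta\,e^{\lambda(s-\Sigma_x+\Sigma_k)}\qquad\text{for }x\ge k.$$

In the Feynman–Kac formula for $\underline w(t,n)$, keep only the paths that satisfy
$$|H_j-(\Sigma_n-\Sigma_j)|\le D\qquad\text{for }k\le j\le n,$$
and that do not jump during $[H_k,t]$. The first requirement has $\widetilde P$-probability at least $\pi_N(D)$. The second costs a factor of at least $e^{-2D}$.

For $s\in[H_j,H_{j-1})$ with $s\le t$, such a path has $X_s\ge j$ and $t-s\le\Sigma_j-\Sigma_k+2D$. Thus $\underline w(t-s,X_s)\le\eta e^{2\lambda D}$ throughout, and the nonlinear term contributes a factor of at least $e^{-1}$. It follows that
$$\underline w(t,n)\ge\eta\,e^{-1-2D-\lambda D}\,\pi_N(D).$$
Lemma 4.1 now gives the claim. ∎

We now use the hypothesis $v=v_0$. By subadditivity,
$$\mathbb ET(0,N)\ge N/v-C=\mathbb E\Sigma_N-C.$$
By Lemma 8.1, the variable $\Sigma_N+CY_N-T(0,N)$ is non-negative, and its mean is $o(\sqrt N)$. Hence $T(0,N)-\Sigma_N=o(\sqrt N)$ in probability.

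For all $k\le N$, Lemmas 8.1 and 4.2(b) give
$$\Sigma_k+CY_N\ \ge\ T(0,k)\ \ge\ T(0,N)-T(k,N)-C\ \ge\ \Sigma_k+\big(T(0,N)-\Sigma_N\big)-CY_N-C.$$
So $\max_{k\le N}|T(0,k)-\Sigma_k|=o(\sqrt N)$ in probability. Item 1 gives the convergence of (8.2) and the value of $\sigma$. ∎

## 9. Open questions

1. Is $\sigma>0$ in Theorem 2.4(a) whenever $f(x,w)=\xi(x)F(w)$ with $\xi$ non-constant?
2. In the setting of Theorem 2.4(b), is the front within $O(\ln t)$ of the front of the PAM?
3. For KPP reactions, ergodicity suffices for homogenization. Is this true in Theorem 2.1? The counterexample of [Zi] for non-convex Hamilton–Jacobi equations suggests that it may not be.

## Appendix A. Auxiliary results

**Lemma A.1.** *Let $a(y,x)$, $x,y\in\mathbb Z^d$, be a shift covariant function of the medium satisfying*
$$a(y,z)\le a(y,x)+a(x,z)+C,\qquad c|x-y|-C\le a(y,x)\le C|x-y|+C.$$
*There is a deterministic norm $\alpha$ such that $a(0,\lfloor nx\rfloor)/n\to\alpha(x)$ almost surely and $\mathbb Ea(0,x)\ge\alpha(x)-C$. Moreover,*
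$$m^{-1}\max_{|x|,|y|\le m}|a(y,x)-\alpha(x-y)|\to0\quad\text{in }L^1.$$

*Proof.* Non-zero shifts are ergodic by (ENV). Kingman's theorem, applied to $a+C$, gives the limit and the bound on the mean in lattice directions. The hypotheses make $a$ Lipschitz in both arguments. So the limit extends to a norm on $\mathbb R^d$, and the convergence extends to all directions. The last claim follows by stationarity and approximation by a finite net. ∎

**Lemma A.2.** *Let $h:[1,\infty)\to[0,\infty)$ be non-decreasing, let $\gamma\in(0,1)$, and suppose that*
$$|h(k+k')-h(k)-h(k')|\le C_0(k+k')^\gamma\qquad\text{for all }k,k'\ge1.$$
*Then $|h(k)-\beta k|\le C_\gamma C_0k^\gamma$ for some $\beta\ge0$.*

*Proof.* Summing the errors along dyadic scales shows that $\lim_j2^{-j}h(2^jk)$ exists and differs from $h(k)$ by at most $C_\gamma C_0k^\gamma$. The limit is additive and non-decreasing in $k$, and hence linear. ∎
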